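\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\cls}{c_{\mathrm{LS}}}
\newcommand{\cp}{\mathrm{cap}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Logarithmic Sobolev inequalities for random interactions and relaxation of spin glasses in the Griffiths phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
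We prove sharp rates of decay to equilibrium for the Glauber dynamics of lattice spin systems with random, possibly frustrated and unbounded, interactions. Under a finite-size mixing condition, the bounds hold without the iterated logarithms present in the estimates of Cesi, Maes and Martinelli. In particular, for the Edwards--Anderson model with Gaussian couplings at high temperature on $\Z^d$, $d\ge2$, the averaged autocorrelation is $\exp(-\Theta((\log t)^{d/(d-1)}))$. This is the law proposed by Randeria, Sethna and Palmer.
\end{abstract}

\section{Introduction}

A spin system with random interactions may relax slowly even when its Gibbs measure is unique and its spatial correlations decay exponentially. The cause is the presence of arbitrarily large regions in which the couplings are those of a low temperature system. The corresponding range of parameters is called the Griffiths phase, after \cite{Gr}. We refer to \cite{Ma} for a survey of its dynamical aspects.

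The basic example is the Edwards--Anderson spin glass, with formal Hamiltonian
$$
H(\sigma)=-\beta\sum_{\{x,y\}:\,|x-y|_1=1}g_{xy}\,\sigma_x\sigma_y,\qquad \sigma\in\{-1,1\}^{\Z^d},
$$
where the $g_{xy}$ are independent standard Gaussian variables. Let $\mu$ be its Gibbs measure for small $\beta>0$, let $(P_t)_{t\ge0}$ be the Glauber semi-group, and put
$$
q(t)=\EE\,\mu(\sigma_0\,P_t\sigma_0),
$$
where $\EE$ is the average over the couplings. A cube of side $\ell$ is strongly ferromagnetic with probability $\exp(-C\ell^d)$, and it then keeps its magnetization for a time $\exp(c\ell^{d-1})$. From such a computation Randeria, Sethna and Palmer \cite{RSP} arrived at the law
\begin{equation}\label{eq:rsp}\tag{\textbf{RSP}}
\exp\big(-C(\log t)^{\frac d{d-1}}\big)\le q(t)\le \exp\big(-c(\log t)^{\frac d{d-1}}\big)
\qquad\text{for large }t.
\end{equation}
See also Bray \cite{Br} for dilute magnets. The computation supports only the first inequality. For the second, one must show that no arrangement of the couplings is substantially more efficient than a cube.

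Rigorous upper bounds were obtained by Gielis and Maes \cite{GM} and by Guionnet and Zegarli\'nski \cite{GZ}, and then in nearly optimal form by Cesi, Maes and Martinelli \cite{CMM}; see also \cite{CMM2,ACCMM}. For general finite range interactions which are strongly mixing with high probability, the theorems of \cite{CMM} bound the distance to equilibrium, almost surely, by
\begin{equation}\label{eq:cmm1}
\exp\Big(-t\exp\big(-C(\log t)^{\frac{d-1}d}(\log\log t)^{d-1}\big)\Big).
\end{equation}
For bounded interactions they bound its average by
\begin{equation}\label{eq:cmm2}
\exp\big(-c(\log t)^{\frac d{d-1}}(\log\log t)^{-d}\big).
\end{equation}
The lower bounds, proved there for the dilute ferromagnet, have no iterated logarithm. To our knowledge this gap has not been closed for frustrated systems, where monotone couplings are not available, and \eqref{eq:rsp} has remained unproved at every positive $\beta$.

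\medskip

In this paper we remove the iterated logarithms from \eqref{eq:cmm1} and \eqref{eq:cmm2}, and we prove \eqref{eq:rsp} at high temperature. We use no monotonicity, and we allow unbounded interactions. Our hypothesis is a mixing condition on a single finite scale. It is of the same kind as the hypotheses of \cite{CMM}, although it is not stated in the same way.

In Section \ref{sec:lsi} we give a criterion for the logarithmic Sobolev inequality (Theorem \ref{th:lsi}). For bounded or Gaussian interactions it says that, for every $V\ge\log n$, the logarithmic Sobolev constant of a box of side $n$ is at most $\exp(CV^{(d-1)/d})$ with probability at least $1-e^{-V}$. The usual approach surrounds the bad regions by corridors of logarithmic width, and this width produces the iterated logarithms. We do not isolate the bad regions. Instead we cut a box of side $D$ in two, and bound the cost of the cut by a maximal flow in a subcritical random network. A flow of value $N$ across a distance $D$ has probability $e^{-cND}$, so the cut costs $O(1+V/D)$. These costs can be summed down to the scale $D=V^{1/d}$. Below that scale we use a deterministic estimate in terms of the $\ell^{d/(d-1)}$ norm of the interaction. It covers the borderline case of Gaussian couplings in the plane.

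In Section \ref{sec:decay} we deduce the almost sure and the averaged decay to equilibrium in the uniform norm (Theorem \ref{th:decay}).

In Section \ref{sec:ea} we prove matching lower bounds for the Edwards--Anderson model (Theorem \ref{th:ea}). For couplings with tails $\exp(-s^a)$, $a>1$, the exponent in \eqref{eq:rsp} becomes $\min(a,\frac d{d-1})$. We do not identify the constants $c$ and $C$, and we do not claim that the mixing condition holds in the whole paramagnetic phase.

The standard facts on Poincar\'e and logarithmic Sobolev inequalities that we use are collected in the Appendix.

\section{A criterion for the logarithmic Sobolev inequality}\label{sec:lsi}

In this section we state the finite-size condition and derive from it a tail estimate for the logarithmic Sobolev constant.

Fix $d\ge2$, a finite set $S$ with at least two elements, and a range $r\ge1$. Put $d'=d/(d-1)$. Distances are taken in the $\ell^\infty$ norm. For $x\in\Z^d$ let $\Delta_x=x+\{0,\dots,r\}^d$, and let $\Phi_x$ be a real function of the spins in $\Delta_x$. We assume that the $\Phi_x$ are independent and, up to translation, identically distributed. Their law is denoted by $\PP$. We put $J_x=\|\Phi_x\|_\infty$ and assume that
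\begin{equation}\label{eq:T}\tag{\textbf{T}}
\EE\exp(\theta J_0^\kappa)<\infty\qquad\text{for some }\theta>0\text{ and some }\kappa\in(1,d'].
\end{equation}
For bounded or Gaussian interactions one can take $\kappa=d'$.

For a finite set $\Lambda\subset\Z^d$ and a boundary condition $\tau$, the measure $\mu_\Lambda^\tau$ on $S^\Lambda$ is proportional to
$$
\exp\Big(-\sum_{x:\,\Delta_x\cap\Lambda\ne\emptyset}\Phi_x(\sigma_\Lambda\tau_{\Lambda^c})\Big).
$$
We write $\mu_x$ and $\var_x$ for the expectation and the variance in the spin at $x$, given all the other spins. The Glauber (heat-bath) dynamics in $\Lambda$ has generator $\sum_{x\in\Lambda}(\mu_xf-f)$ and Dirichlet form
$$
\cE(f)=\sum_{x\in\Lambda}\mu_\Lambda^\tau(\var_xf).
$$
Let $\trel(\Lambda)$ and $\cls(\Lambda)$ be the smallest constants such that, for all $\tau$ and all $f$,
$$
\var_{\mu_\Lambda^\tau}(f)\le\trel(\Lambda)\,\cE(f),\qquad
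\ent_{\mu_\Lambda^\tau}(f^2)\le\cls(\Lambda)\,\cE(f).
$$

Given an integer $L\ge r$, the \emph{blocks} are the cubes $B_u=Lu+\{0,\dots,L-1\}^d$, $u\in\Z^d$. For $U\subset\Z^d$ we put $B_U=\bigcup_{u\in U}B_u$. We also put
$$
B_u^+=\bigcup_{|v-u|\le1}B_v,\qquad \Lambda_n=\bigcup_{|u|\le n}B_u,\qquad
\eps=\tfrac13\,(5^de^2)^{-4^d}.
$$
If a set $\Delta_x$ meets both $B_u$ and $B_v$, then $|u-v|\le1$.

\begin{definition}
The site $u$ is \emph{good} if, for every union of blocks $\Lambda$ with $B_u\subset\Lambda\subset B_u^+$, all $\tau,\tau'$ which agree on $B_u^+\setminus\Lambda$, and all $\xi\in S^{B_u}$,
$$
\mu_\Lambda^{\tau'}(\sigma_{B_u}=\xi)\ge(1-\eps)\,\mu_\Lambda^{\tau}(\sigma_{B_u}=\xi).
$$
Otherwise $u$ is \emph{bad}. The finite-size condition is
\begin{equation}\label{eq:FS}\tag{\textbf{FS}}
\PP(0\text{ is bad})\le\eps\qquad\text{for some }L\ge r.
\end{equation}
\end{definition}

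From now on $L$ is such an integer. The letters $c$ and $C$ denote positive constants which depend only on $d$, $r$, $S$, $L$, $\kappa$ and $\PP$, and which may change from line to line.

\begin{theorem}\label{th:lsi}
Assume \eqref{eq:T} and \eqref{eq:FS}. Let $n\ge2$ and $V\ge\log n$. Then, with probability at least $1-e^{-V}$,
$$
\cls(\Lambda_n)\le\exp\big(CV^{1/\kappa}\big)
\qquad\text{and}\qquad
\min_{\tau,\sigma}\mu_{\Lambda_n}^\tau(\sigma)\ge\exp(-Cn^dV).
$$
\end{theorem}

\begin{remark}\label{rem:energy}
Put $K_u=\sum_{x:\,\Delta_x\cap B_u\neq\emptyset}J_x$. For every $\eta$ and $\xi$, the probability $\mu_{B_u}^\eta(\xi)$ lies between $|S|^{-L^d}e^{-2K_u}$ and $|S|^{-L^d}e^{2K_u}$. Averaging over $\eta$ gives
\begin{equation}\label{eq:energy}
\mu_\Lambda^{\tau'}(\sigma_{B_u}=\xi)\ge e^{-4K_u}\mu_\Lambda^{\tau}(\sigma_{B_u}=\xi)
\end{equation}
for all finite $\Lambda\supset B_u$ and all $\tau,\tau'$. In particular $u$ is good whenever $4K_u\le\eps$.
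\end{remark}

\begin{example}\label{ex:high}
By Remark \ref{rem:energy}, any random interaction satisfies \eqref{eq:FS}, with $L=r$, once it is multiplied by a small enough $\beta$. The same holds at any temperature under strong enough dilution.

The condition is not limited to weak interactions. Suppose that a deterministic interaction satisfies the inequality in the definition with $\eps/2$ in place of $\eps$. This is the case, for a suitable $L$, under the strong mixing condition of Martinelli and Olivieri for multiples of a cube \cite{MO}. The inequality involves finitely many terms $\Phi_x$, and both of its sides are positive and continuous in them. Hence \eqref{eq:FS} holds for every random perturbation which is small in probability, whatever its sign and its size on rare sites.
\end{example}

The proof of Theorem \ref{th:lsi} rests on three estimates, which we establish first.

\subsection*{A deterministic bound on the relaxation time}

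The following bound holds for every interaction. The geometric step is a version, for cubes, of the sphere separators of Miller, Teng, Thurston and Vavasis \cite{MTTV}. For the use of recursive cuts to bound relaxation times, see \cite{Ma,BKMP}.

\begin{proposition}\label{prop:det}
There is a constant $A$, depending only on $d$ and $r$, such that for every finite $\Lambda\subset\Z^d$,
$$
\log\trel(\Lambda)\le A\Big(\sum_{x:\,\Delta_x\cap\Lambda\ne\emptyset}J_x^{d'}\Big)^{1/d'}.
$$
\end{proposition}

\begin{proof}
We may set to zero the terms $\Phi_x$ with $\Delta_x\cap\Lambda=\emptyset$. Call $\sum_{x\in X}J_x^{d'}$ the mass of a set $X$, and let $w$ be the total mass. We argue by induction on the number of non-zero terms. If there is none, the measure is a product and $\trel(\Lambda)\le1$.

Let $w>0$ and $\delta=4^{-d}/2$. Write $Q(z,s)=\{x:|x-z|\le s\}$. Let $s\ge0$ be the smallest integer for which some cube $Q(z,s)$ has mass at least $\delta w$, and fix such a $z$. We shall find a set $X$ with
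\begin{equation}\label{eq:sep}
\sum_{x\in X}J_x\le A_0\,w^{1/d'},\qquad A_0=\max\big((4r+1)^d,14r\big),
\end{equation}
such that deleting the terms indexed by $X$ leaves a product of at most two systems, each of mass at most $(1-\delta)w$.

If $s\le2r$, take $X=Q(z,s)$. Then \eqref{eq:sep} holds because each $J_x$ is at most $w^{1/d'}$.

If $s>2r$, then $s\ge3$, so $Q(z,3s)$ is covered by $4^d$ cubes of radius $s-1$. Its mass is therefore at most $w/2$. For each of the $s$ integers $\varrho\in[s+r,2s+r-1]$, let $X_\varrho$ be the set of $x$ such that $\Delta_x$ meets both $Q(z,\varrho)$ and its complement. Any such $x$ satisfies $\varrho-r<|x-z|\le\varrho+r$. Thus $X_\varrho\subset Q(z,3s)$, and each $x$ belongs to at most $2r$ of these sets. By H\"older's inequality, for some $\varrho$,
$$
\sum_{x\in X_\varrho}J_x\le\frac{2r}{s}\sum_{x\in Q(z,3s)}J_x\le\frac{2r}s\,(6s+1)\,w^{1/d'}\le14r\,w^{1/d'}.
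$$
Take $X=X_\varrho$. After the deletion, the spins inside and outside $Q(z,\varrho)$ are independent. The inner system has mass at most $w/2$. The outer system has no term indexed by $Q(z,s)$, so its mass is at most $(1-\delta)w$.

In both cases each remaining system has fewer non-zero terms than the original one. By the perturbation and product properties (A1) and (A2) of the Appendix, and by the induction hypothesis,
$$
\log\trel(\Lambda)\le2A_0\,w^{1/d'}+A(1-\delta)^{1/d'}w^{1/d'}.
$$
The induction closes with $A=2A_0/(1-(1-\delta)^{1/d'})$.
\end{proof}

\subsection*{Mixing across a slab}

Put $\rho_u=1-\eps$ if $u$ is good, and $\rho_u=e^{-4K_u}$ if $u$ is bad. By Remark \ref{rem:energy} we always have $0<\rho_u<1$. Let $\Lambda$ be any finite union of blocks containing $B_u$, and let $\tau,\tau'$ agree on $B_u^+\setminus\Lambda$. Then
\begin{equation}\label{eq:local}
\mu_\Lambda^{\tau'}(\sigma_{B_u}=\xi)\ge\rho_u\,\mu_\Lambda^{\tau}(\sigma_{B_u}=\xi)\qquad\text{for all }\xi.
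\end{equation}
For bad $u$ this is \eqref{eq:energy}. For good $u$, condition both measures on the spins outside $\Lambda\cap B_u^+$, apply the definition, and average.

A \emph{rectangle} is a product of $d$ finite intervals of $\Z$. A \emph{slab} is a quadruple $\Sigma=(U,i,k,m)$, where $U$ is a rectangle, $i\le d$ is a direction, and $k$ and $m\ge1$ are integers, such that the two overlapping rectangles
$$
U_1=\{u\in U:u_i\le k+2m\},\qquad U_2=\{u\in U:u_i>k\}
$$
are proper subsets of $U$. A \emph{crossing} of $\Sigma$ is a sequence of distinct sites of $U$, with consecutive sites at distance at most $2$, which starts in $\{u_i\ge k+2m-1\}$ and ends in $\{u_i\le k+1\}$. Every crossing has at least $m$ sites.

Given the interaction, declare each site $u$ \emph{open} with probability $1-\rho_u$, independently. Let $p(\Sigma)$ be the probability that no crossing is entirely open. It is a function of the interaction.

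The next lemma is a block form of the disagreement percolation of van den Berg and Maes \cite{vdBM}; see also \cite{vdB}. We need it also when $p(\Sigma)$ is very small.

\begin{lemma}\label{lem:coupling}
Let $\Sigma$ be a slab, and let $\mu=\mu_{B_U}^\tau$ for some $\tau$. Let $Y$ and $Z$ be the configurations on $B_{U\setminus U_1}$ and on $B_{U\setminus U_2}$. Then, for all $y$ and $z$,
$$
p(\Sigma)\le\frac{\mu(Z=z\mid Y=y)}{\mu(Z=z)}\le\frac1{p(\Sigma)}.
$$
\end{lemma}

\begin{proof}
It is enough to show that, for all $y,y'$ and $z$,
\begin{equation}\label{eq:ratio}
\mu(Z=z\mid Y=y')\ge p(\Sigma)\,\mu(Z=z\mid Y=y),
\end{equation}
and then to average over $y$ or over $y'$.

Sample the open sites. We build configurations $\sigma$ and $\sigma'$ on $B_{U_1}$, with laws $\mu(\cdot\mid Y=y)$ and $\mu(\cdot\mid Y=y')$, one block at a time. We keep a set $R\subset U_1$ of revealed sites and a set $F$. Initially $R=\emptyset$ and $F=U\setminus U_1$. At every stage the spins already fixed in the two systems, boundary spins included, agree outside $B_F$.

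Suppose that some $u\in U_1\setminus R$ has $\dist(u,F)=2$, and take the first such $u$ in a fixed order. Let $\pi$ and $\pi'$ be the conditional laws of the spins in $B_u$ in the two systems, given the spins already fixed. Since $B_u^+$ does not meet $B_F$, inequality \eqref{eq:local} gives $\pi'\ge\rho_u\pi$. Draw $\sigma_{B_u}$ from $\pi$, independently of the state of $u$.
\begin{itemize}
\item If $u$ is closed, put $\sigma'_{B_u}=\sigma_{B_u}$.
\item If $u$ is open, draw $\sigma'_{B_u}$ from $(\pi'-\rho_u\pi)/(1-\rho_u)$ and add $u$ to $F$.
\end{itemize}
In both cases add $u$ to $R$. The state of $u$ had not been examined before this step. Hence, given the past, $\sigma'_{B_u}$ has law $\pi'$.

When no such $u$ remains, every unrevealed site is at distance $1$, or at distance at least $3$, from $F$. No $\Delta_x$ meets blocks of both types. Moreover, the two systems agree on all the fixed blocks adjacent to a block of the second type. The conditional laws on the blocks of the second type therefore coincide, and we give $\sigma$ and $\sigma'$ the same values there. We complete each configuration on the blocks of the first type according to its own conditional law.

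Both configurations have the required laws. The order of the steps depends only on the open sites, and each part of $\sigma$ is drawn from its conditional law given the earlier parts. So $\sigma$ is independent of the open sites.

Finally, $\sigma=\sigma'$ on $B_u$ whenever $u\in U_1$ and $\dist(u,F)\ge2$. Each site added to $F$ is open and lies at distance $2$ from an earlier element of $F$. If $F$ comes within distance $1$ of $U\setminus U_2$, there is thus an open crossing. Consequently the event that $\sigma$ equals $z$ on $B_{U\setminus U_2}$ and no crossing is open is contained in the event that $\sigma'$ equals $z$ there. By independence, this gives \eqref{eq:ratio}.
\end{proof}

\subsection*{Crossing probabilities and maximal flows}

We now estimate the lower tail of $p(\Sigma)$. We combine the sprinkling argument of Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR} with the max-flow min-cut theorem.

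\begin{proposition}\label{prop:flow}
Assume \eqref{eq:T} and \eqref{eq:FS}. There is a constant $T$ such that, for every slab $\Sigma=(U,i,k,m)$ with $m\ge\log|U|$ and every $v>0$,
\begin{align}
\PP\big(p(\Sigma)<\tfrac12e^{-Tv/m}\big)&\le2e^{-v},\label{eq:flow1}\\
\PP\big(1-p(\Sigma)>e^{-m/2}\big)&\le e^{-m/2}.\label{eq:flow2}
\end{align}
\end{proposition}

\begin{proof}
We generate the open sites in two rounds. In the first round, \emph{mark} every bad site, and mark each good site independently with probability $2\eps$. In the second round, close each marked site independently, with probability $1/2$ if it is good and $\rho_u$ if it is bad. The open sites are the marked sites which have not been closed. They have the required law. Let $\mathbf P$ be the joint law of the interaction and the marks.

For $T\ge1$, define integer capacities by
$$
\cp_u=\max\big(1,\lceil4K_u/T\rceil\big)\ \text{ if $u$ is marked},\qquad \cp_u=0\ \text{ otherwise}.
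$$
A marked site $u$ is closed in the second round with probability at least $e^{-T\cp_u}$.

By \eqref{eq:FS} we have $\mathbf P(\cp_u\ge1)\le3\eps$. For $j\ge2$, the event $\cp_u\ge j$ implies $K_u>jT/8$. Also $\EE e^{K_u}<\infty$, because $\kappa>1$. We can therefore fix $T$ so large that
$$
\mathbf P(\cp_u\ge j)\le(3\eps)^j\qquad\text{for all }j\ge0.
$$
The variable $\cp_u$ depends only on the coin used to mark $u$ and on the terms $\Phi_x$ with $x\in B_{u+\{-2,\dots,1\}^d}$. So the capacities in one residue class modulo $4\Z^d$ are independent. Given non-negative integers $(n_u)_{u\in U}$, keep only the class with the largest sum of the $n_u$. This gives
\begin{equation}\label{eq:caps}
\mathbf P(\cp_u\ge n_u\text{ for all }u\in U)\le(3\eps)^{4^{-d}\sum_un_u}=(5^de^2)^{-\sum_un_u}.
\end{equation}

Let $M$ be the least total capacity of a subset of $U$ which meets every crossing. If all the marked sites of a minimizing set are closed, then no crossing is open. Hence
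\begin{equation}\label{eq:sprinkle}
p(\Sigma)\ge\mathbf E\big[e^{-TM}\,\big|\,\Phi\big].
\end{equation}

Let $N\ge1$ be an integer, and suppose $M\ge N$. By the max-flow min-cut theorem for integer vertex capacities, there are $N$ crossings, not necessarily different, which together visit each site $u$ at most $\cp_u$ times. Keep only the first $m$ sites of each crossing. There are at most $(|U|5^{dm})^N$ possibilities for these $N$ sequences, and each possibility makes $Nm$ visits in total. By \eqref{eq:caps},
\begin{equation}\label{eq:maxflow}
\mathbf P(M\ge N)\le\big(|U|\,e^{-2m}\big)^N\le e^{-mN}.
\end{equation}

Take $N=\lceil v/m\rceil$. By Markov's inequality, $\mathbf P(M\ge N\mid\Phi)\le1/2$ outside an event of probability at most $2e^{-v}$. In that case \eqref{eq:sprinkle} gives $p(\Sigma)\ge\frac12e^{-T(N-1)}\ge\frac12e^{-Tv/m}$. This proves \eqref{eq:flow1}.

Finally, \eqref{eq:sprinkle} gives $1-p(\Sigma)\le\mathbf P(M\ge1\mid\Phi)$. So \eqref{eq:flow2} follows from \eqref{eq:maxflow} with $N=1$ and Markov's inequality.
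\end{proof}

\subsection*{Proof of Theorem \ref{th:lsi}}

After increasing $C$, we may assume that $V$ exceeds a large constant. Put $v=5dV$. We consider only rectangles $U\subset[-n,n]^d$. We write $D(U)$ for the number of sites on a longest side of $U$, and we abbreviate $\trel(B_U)$ and $\cls(B_U)$ to $\trel(U)$ and $\cls(U)$. Consider the following properties.
\begin{itemize}
\item[(a)] Every rectangle with $D(U)\le V^{1/d}$ satisfies $\sum_{x:\,\Delta_x\cap B_U\ne\emptyset}J_x^\kappa\le C_1V$.
\item[(b)] Every slab with $m\ge\log|U|$ satisfies $p(\Sigma)\ge\frac12e^{-Tv/m}$.
\item[(c)] Every slab with $m\ge\max(\log|U|,2v)$ satisfies $1-p(\Sigma)\le e^{-m/2}$.
\end{itemize}
The sum in (a) has at most $(2L)^dV$ independent terms. By \eqref{eq:T} and Chernoff's bound, it exceeds $C_1V$ with probability at most $e^{-v}$, provided $C_1$ is large. Since $n\le e^V$, there are at most $e^{4dV}$ rectangles and at most $e^{4dV}$ slabs. By Proposition \ref{prop:flow}, properties (a), (b) and (c) hold together with probability at least $1-4e^{-dV}\ge1-e^{-V}$. We assume from now on that they hold.

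By (a), $J_x\le CV$ for every $x$ such that $\Delta_x$ meets $\Lambda_n$. Hence, for every rectangle,
\begin{equation}\label{eq:min}
\min_{\tau,\sigma}\mu_{B_U}^\tau(\sigma)\ge\exp(-C|U|V).
\end{equation}
This contains the second assertion of the theorem.

In Steps 2 and 3 below we repeatedly replace a rectangle by a smaller one, in which a longest side has been multiplied by at most $3/4$. Along any such sequence the longest sides satisfy
\begin{equation}\label{eq:geom}
D_{j+1}\le D_j,\qquad D_{j+d}\le\tfrac34D_j.
\end{equation}
When we cut $U$ in the direction $i$ of a longest side, we number the $i$-th coordinates $1,\dots,D$, where $D=D(U)$.

\medskip\noindent\emph{Step 1: $D\le V^{1/d}$.} Since $\kappa\le d'$, the $\ell^{d'}$ norm is at most the $\ell^\kappa$ norm. Proposition \ref{prop:det} and (a) give
$$
\trel(U)\le\exp(CV^{1/\kappa}).
$$

\medskip\noindent\emph{Step 2: $V^{1/d}<D\le V^3$.} Take the slab with $m=\lfloor D/6\rfloor$ and $k=2m$. As $V$ is large, $m\ge d\log D\ge\log|U|$, and both $U_1$ and $U_2$ have length at most $3D/4$ in direction $i$. Given $Y$, the spins in $B_{U_1}$ have a law of the form $\mu_{B_{U_1}}^{\tau'}$, and similarly for $Z$ and $B_{U_2}$. Each spin belongs to at most two of these sets. So Lemma \ref{lem:coupling}, Lemma \ref{lem:two}$(i)$ of the Appendix and (b) yield
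$$
\trel(U)\le\frac2{p(\Sigma)}\max_{l=1,2}\trel(U_l)\le4e^{CV/D}\max_{l=1,2}\trel(U_l).
$$
Iterate this until Step 1 applies. By \eqref{eq:geom} there are at most $C\log V$ iterations, and $\sum_j1/D_j\le4dV^{-1/d}$. Since $1-1/d\le1/\kappa$, we obtain
$$
\trel(U)\le\exp\big(C\log V+CV^{1-1/d}+CV^{1/\kappa}\big)\le\exp(CV^{1/\kappa}).
$$
By (A3) and \eqref{eq:min}, passing from $\trel$ to $\cls$ costs a factor at most $CV^{3d+1}$. Thus
\begin{equation}\label{eq:middle}
\cls(U)\le\exp(CV^{1/\kappa})\qquad\text{whenever }D(U)\le V^3.
\end{equation}

\medskip\noindent\emph{Step 3: $D>V^3$.} Here we average over disjoint overlaps, as in \cite{Ce,DPP}. Put $m=\lfloor\sqrt D\rfloor$ and $s=\lfloor\sqrt D/8\rfloor$, and consider the $s$ slabs with
$$
k=\lceil D/3\rceil+2m(j-1),\qquad j=1,\dots,s.
$$
Their overlaps $U_1\cap U_2$ are pairwise disjoint. All the rectangles $U_1$ and $U_2$ have length at most $3D/4$ in direction $i$. Let $c^*$ be the largest of their logarithmic Sobolev constants.

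Since $m\ge\max(\log|U|,2v)$, property (c) and Lemma \ref{lem:coupling} show that the hypothesis of Lemma \ref{lem:two}$(ii)$ holds with $\delta=2e^{-m/2}$. Hence, for $\mu=\mu_{B_U}^\tau$ and each of these slabs,
$$
(1-4e^{-m/2})\,\ent_\mu(f^2)\le c^*\Big(\cE(f)+\sum_{x\in B_{U_1\cap U_2}}\mu(\var_xf)\Big).
$$
Averaging over the $s$ slabs gives
$$
\cls(U)\le\frac{1+1/s}{1-4e^{-m/2}}\,c^*\le\big(1+CD^{-1/2}\big)\,c^*.
$$
Start from $U=[-n,n]^d$ and iterate until \eqref{eq:middle} applies. By \eqref{eq:geom}, the product of the factors $1+CD_j^{-1/2}$ is bounded by a constant. The theorem follows. \qed

\section{Logarithmic Sobolev inequality and decay to equilibrium}\label{sec:decay}

In this section we pass to the infinite lattice. Let $(P_t)_{t\ge0}$ be the semi-group with generator $\sum_{x\in\Z^d}(\mu_xf-f)$. The rates are bounded and have finite range, so this semi-group exists for every interaction. Every Gibbs measure is reversible for it \cite{Ma}. A function is \emph{local} if it depends on finitely many spins.

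\begin{theorem}\label{th:decay}
Assume \eqref{eq:T} and \eqref{eq:FS}. Almost surely there is a unique Gibbs measure $\mu$, and the following hold.

\noindent$(i)$ Almost surely, for every local $f$ and all sufficiently large $t$,
$$
\|P_tf-\mu(f)\|_\infty\le\exp\Big(-t\exp\big(-C(\log t)^{1/\kappa}\big)\Big).
$$
\noindent$(ii)$ For every local $f$ there is $C_f<\infty$ such that, for all $t\ge2$,
$$
\EE\,\|P_tf-\mu(f)\|_\infty\le C_f\exp\big(-c(\log t)^\kappa\big).
$$
\end{theorem}

\begin{remark}
For bounded interactions $\kappa=d'$, and these are \eqref{eq:cmm1} and \eqref{eq:cmm2} with the factors $\log\log t$ removed. The same rates hold for Gaussian interactions in every dimension $d\ge2$.
\end{remark}

\begin{proof}
We use the classical route from finite volume inequalities to uniform ergodicity; see \cite{SZ,Ma}. Put
$$
\omega_t(f)=\sup_{\eta,\eta'}|P_tf(\eta)-P_tf(\eta')|,\qquad n=\lceil2e^2(2r+1)^dt\rceil.
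$$
Fix a boundary condition $\tau$. Let $P_t^{n}$ be the semi-group in $\Lambda_n$ with that boundary condition, and let $\mu^n=\mu_{\Lambda_n}^\tau$. By the finite speed of propagation (A5), for all $t$ beyond a threshold depending only on $f$ and the fixed parameters,
$$
\omega_t(f)\le C_fe^{-t}+2\|P^n_tf-\mu^n(f)\|_\infty.
$$
Let $V\ge\log n$. On the event of Theorem \ref{th:lsi}, the entropy decay (A4) then gives
\begin{equation}\label{eq:osc}
\omega_t(f)\le C_f\Big(e^{-t}+(t^dV)^{1/2}\exp\big(-2t\,e^{-C_2V^{1/\kappa}}\big)\Big),
\end{equation}
where $C_2$ is the constant of that theorem.

First take $V=2\log n$. By the Borel--Cantelli lemma, almost surely the event of Theorem \ref{th:lsi} holds for all large $n$. Then \eqref{eq:osc} bounds $\omega_t(f)$, for large $t$, by the right-hand side of $(i)$, with a suitable $C$. In particular $\omega_t(f)\to0$ for every local $f$. Gibbs measures exist by compactness. Any Gibbs measure $\mu$ is invariant, so it satisfies $\|P_tf-\mu(f)\|_\infty\le\omega_t(f)$. This proves uniqueness and $(i)$.

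Next take $V=(\log t/(2C_2))^\kappa$. Since $\kappa>1$, we have $V\ge\log n$ for large $t$. With this choice the right-hand side of \eqref{eq:osc} is at most $C_fe^{-\sqrt t}$ for large $t$. On the complementary event, whose probability is at most $e^{-V}$, we use $\omega_t(f)\le2\|f\|_\infty$. This proves $(ii)$.
\end{proof}

\section{The Edwards--Anderson model}\label{sec:ea}

In this section we show that the exponents obtained above are exact for spin glasses. Let $S=\{-1,1\}$, $r=1$, and
$$
\Phi_x(\sigma)=-\beta\sum_{i=1}^dg_{x,x+e_i}\,\sigma_x\sigma_{x+e_i},
$$
where the couplings are independent copies of a real variable $g$. We assume that $0$ belongs to the support of $g$. We also assume that, for some $a>1$, some $b_1,b_2>0$ and all large $s$,
\begin{equation}\label{eq:tails}
\exp(-b_1s^a)\le\PP(g\ge s)\le\PP(|g|\ge s)\le\exp(-b_2s^a).
\end{equation}
Then \eqref{eq:T} holds with $\kappa=\min(a,d')$. Gaussian couplings correspond to $a=2$, and hence to $\kappa=d'$ in every dimension $d\ge2$.

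\begin{theorem}\label{th:ea}
Let $\kappa=\min(a,\frac d{d-1})$, and let $\beta>0$ be such that \eqref{eq:FS} holds. This is the case for all sufficiently small $\beta>0$.

\noindent$(i)$ The autocorrelation $q(t)=\EE\,\mu(\sigma_0P_t\sigma_0)$ satisfies, for all large $t$,
$$
\exp\big(-C(\log t)^\kappa\big)\le q(t)\le\exp\big(-c(\log t)^\kappa\big).
$$
\noindent$(ii)$ Almost surely, for all large $n$,
$$
\exp\big(c(\log n)^{1/\kappa}\big)\le\trel(\Lambda_n)\le\cls(\Lambda_n)\le\exp\big(C(\log n)^{1/\kappa}\big).
$$
In particular, \eqref{eq:rsp} holds for Gaussian couplings at high temperature.
\end{theorem}

The lower bounds come from the rare region argument of \cite{RSP}, made rigorous for dilute ferromagnets in \cite{CMM}. We need the following version of it. We use the convention $\mathrm{sign}(0)=1$.

\begin{lemma}\label{lem:trap}
For every large $s$ there exist a set $Q\subset\Z^d$ of diameter at most $Cs$, a convex combination $\varphi$ of the spins in $Q$, and an event $\mathcal A$ with the following properties.

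The event $\mathcal A$ depends only on the couplings of the edges meeting $Q$, and $\PP(\mathcal A)\ge\exp(-Cs^\kappa)$. On $\mathcal A$, for every Gibbs measure $\mu$ in a finite or infinite volume containing $Q$, the function $h=\mathrm{sign}(\varphi)$ satisfies
$$
\mu(\varphi h)\ge\tfrac13,\qquad\cE(h)\le e^{-s}\,\var_\mu(h),\qquad\var_\mu(h)>0.
$$
\end{lemma}

\begin{proof}
In both cases below, $\nu$ is the Gibbs measure in $Q$ with free boundary condition. It is invariant under the global spin flip.

\medskip\noindent\emph{Case $\kappa=d'$.} We use the following theorem of Deuschel and Pisztora \cite{DP}. There are $p_0<1$ and $c_1>0$ such that, for Bernoulli percolation of parameter at least $p_0$ in a cube of large side $\ell$, some cluster contains at least $3/4$ of the sites with probability at least $1-\exp(-c_1\ell^{d-1})$. The statement for sites implies the one for bonds: declare $x$ open when the $d$ edges $\{x,x+e_i\}$ are open.

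Let $Q$ be a cube of side $\ell$, and let $\varphi=|Q|^{-1}\sum_{x\in Q}\sigma_x$. Choose $G$ so large that $p=1-e^{-2G}$ satisfies $p/(2-p)\ge p_0$. Let $\mathcal A$ be the event that $\beta g_e\ge G$ on the edges inside $Q$, and $\beta|g_e|\le c_1/(16d)$ on the $2d\ell^{d-1}$ edges leaving $Q$. Then $\PP(\mathcal A)\ge\exp(-C\ell^d)$.

On $\mathcal A$ the measure $\nu$ is ferromagnetic. Its random-cluster representation dominates Bernoulli bond percolation of parameter $p/(2-p)$, and the spins are constant on each cluster \cite{Gri}. A cluster containing $3/4$ of the sites forces $|\varphi|\ge1/2$. With $b=c_1\ell^{d-1}/4$, we obtain
$$
\nu(|\varphi|<\tfrac12)\le e^{-4b}.
$$
By symmetry, $\nu(h=\pm1)\ge1/3$ for large $\ell$.

The marginal of $\mu$ on $Q$ has a density between $e^{-b}$ and $e^b$ with respect to $\nu$. Therefore
$$
\mu(|\varphi|<\tfrac12)\le e^{-3b},\qquad\mu(\varphi h)=\mu(|\varphi|)\ge\tfrac13,\qquad\var_\mu(h)\ge\tfrac23e^{-b}.
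$$
The quantity $\var_xh$ is at most $1$, and it vanishes unless $x\in Q$ and $|\varphi|\le2/|Q|$. So $\cE(h)\le\ell^de^{-3b}$. It remains to take $\ell=\lceil Cs^{1/(d-1)}\rceil$ with $C$ large.

\medskip\noindent\emph{Case $\kappa=a<d'$.} Let $Q=\{0,e_1\}$ and $\varphi=h=\sigma_0$. Let $\mathcal A$ be the event that $\beta g_{0,e_1}\ge s$, and $\beta|g_e|\le1$ on the edges leaving $Q$. By \eqref{eq:tails}, $\PP(\mathcal A)\ge\exp(-Cs^a)$.

On $\mathcal A$ the local field at $0$ has modulus at least $s-2d$. Hence $\cE(h)\le4e^{-2(s-2d)}$. The marginal of $\mu$ on $Q$ is at least $e^{-8d}\nu$, so $\var_\mu(h)\ge e^{-8d}$. Also $\mu(\varphi h)=1$. The claim follows for large $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ea}]
Condition \eqref{eq:FS} holds for small $\beta$ by Example \ref{ex:high}.

By uniqueness, $\mu$ is invariant under the spin flip, so $\mu(\sigma_0)=0$. The upper bound in $(i)$ is then a consequence of Theorem \ref{th:decay}$(ii)$. The upper bound in $(ii)$ follows from Theorem \ref{th:lsi} with $V=2\log n$ and the Borel--Cantelli lemma. The middle inequality is part of (A3).

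For the lower bound in $(i)$, apply Lemma \ref{lem:trap} with $s=\log(72t)$. Norms are taken in $L^2(\mu)$. The spectral theorem and the inequality $(1-e^{-x})^2\le x$ give $\|h-P_{t/2}h\|^2\le\frac t2\cE(h)$. On $\mathcal A$ this is at most $1/144$. Since $|\varphi|\le1$ and $|h|=1$, we get on $\mathcal A$
$$
\|P_{t/2}\varphi\|\ge\mu(\varphi\,P_{t/2}h)\ge\mu(\varphi h)-\|h-P_{t/2}h\|\ge\tfrac14.
$$
By reversibility and translation invariance, $\EE\|P_{t/2}\sigma_x\|^2=q(t)$ for every $x$. Convexity now gives
$$
q(t)\ge\EE\|P_{t/2}\varphi\|^2\ge\tfrac1{16}\PP(\mathcal A)\ge\exp\big(-C(\log t)^\kappa\big).
$$

For the lower bound in $(ii)$, take $s=c(\log n)^{1/\kappa}$ with $c$ so small that $\PP(\mathcal A)\ge n^{-1/2}$. For large $n$, the box $\Lambda_n$ contains $n$ translates of $Q$ at mutual distances at least $2$. The corresponding translates of $\mathcal A$ are independent, so the probability that none occurs is at most $e^{-\sqrt n}$. If one occurs, the corresponding test function $h$ shows that $\trel(\Lambda_n)\ge e^s$. We conclude with the Borel--Cantelli lemma.
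\end{proof}

\section{Appendix: Poincar\'e and logarithmic Sobolev inequalities}

We list here the standard facts used above. In (A1)--(A4) the measures are strictly positive on a finite product space, and $\cE$ is the heat-bath Dirichlet form. We write $\trel(\mu)$ and $\cls(\mu)$ for the optimal constants of a measure $\mu$, and $\mu_*$ for its smallest atom.

\begin{itemize}
\item[(A1)] \emph{Perturbation} \cite{HS}. If $\mu$ is proportional to $e^{-W}\nu$, then $\trel(\mu)\le e^{2\|W\|_\infty}\trel(\nu)$. Indeed, $\var_\mu(f)$ and $\mu(\var_xf)$ are infima of $\mu((f-\psi)^2)$ over classes of functions $\psi$ which do not depend on $\mu$.

\item[(A2)] \emph{Products.} We have $\trel(\mu\otimes\nu)\le\max(\trel(\mu),\trel(\nu))$. For a single spin, $\trel=1$.

\item[(A3)] \emph{Comparison of the constants} \cite{DSC}. We have
$$
2\,\trel(\mu)\le\cls(\mu)\le\big(2+\log(1/\mu_*)\big)\,\trel(\mu).
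$$

\item[(A4)] \emph{Entropy decay} \cite{DSC}. The relative entropy with respect to $\mu$ contracts by a factor $e^{-4t/\cls(\mu)}$ in time $t$. By Pinsker's inequality,
$$
\|P_tf-\mu(f)\|_\infty\le\|f\|_\infty\sqrt{2\log(1/\mu_*)}\;e^{-2t/\cls(\mu)}.
$$

\item[(A5)] \emph{Finite speed of propagation} \cite{Ma}. Suppose that $f$ depends on the spins in $[-R,R]^d$, and that $n\ge\max(2R,2e^2(2r+1)^dt)$. Let $P_t^n$ be the semi-group in $\Lambda_n$ with any boundary condition. Then, for every interaction and every initial configuration $\eta$,
$$
|P_tf(\eta)-P_t^nf(\eta_{\Lambda_n})|\le C_fe^{-t}.
$$
To see this, run both processes with the same Poisson clocks and the same update variables. A discrepancy at a given site of $[-R,R]^d$ requires a chain of $j\ge n/2$ successive rings, at sites a distance at most $r$ apart. The probability of such a chain is at most $\sum_{j\ge n/2}((2r+1)^dt)^j/j!\le2e^{-n/2}$.
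\end{itemize}

The last lemma gives the two-block estimates. Part $(ii)$ is a form of the quasi-factorization of entropy of \cite{Ce,DPP}.

\begin{lemma}\label{lem:two}
Let $Y$ and $Z$ be random variables on a finite probability space $(\Omega,\mu)$, and put $\lambda(y,z)=\mu(Z=z\mid Y=y)/\mu(Z=z)$.

\noindent$(i)$ If $\lambda\ge p$ for some $p\in(0,1)$, then for every $f$,
$$
p\,\var_\mu(f)\le\mu\big(\var(f\mid Y)\big)+\mu\big(\var(f\mid Z)\big).
$$
\noindent$(ii)$ If $|\lambda-1|\le\delta$, then for every $f\ge0$,
$$
(1-2\delta)\,\ent_\mu(f)\le\mu\big(\ent(f\mid Y)\big)+\mu\big(\ent(f\mid Z)\big).
$$
\end{lemma}

\begin{proof}
Write $f_Y=\mu(f\mid Y)$ and $f_Z=\mu(f\mid Z)$.

$(i)$ The joint law of $(Y,Z)$ is $p$ times the product of its marginals, plus $1-p$ times another coupling of them. So the correlation between a function of $Y$ and a function of $Z$ is at most $1-p$. Let $\mu(f)=0$, and put $\Gamma=\|f_Y\|^2+\|f_Z\|^2$. Then
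$$
\Gamma^2=\mu\big(f(f_Y+f_Z)\big)^2\le\|f\|^2\|f_Y+f_Z\|^2\le(2-p)\,\|f\|^2\,\Gamma.
$$
The right-hand side of $(i)$ equals $2\|f\|^2-\Gamma$, which is therefore at least $p\|f\|^2$.

$(ii)$ We may assume that $f>0$ and $\mu(f)=1$. By Jensen's inequality,
\begin{align*}
\ent_\mu(f)-\mu\big(\ent(f\mid Y)\big)-\mu\big(\ent(f\mid Z)\big)
&=\mu\Big(f\log\frac{f_Yf_Z}f\Big)\\
&\le\log\mu(f_Yf_Z)\le\mu\big((f_Y-1)(f_Z-1)\big).
\end{align*}
The last expression is the integral of $(\lambda-1)(f_Y-1)(f_Z-1)$ against the product of the marginals. It is at most $\delta\|f_Y-1\|_1\|f_Z-1\|_1\le\delta\|f-1\|_1^2$. By Pinsker's inequality, this is at most $2\delta\,\ent_\mu(f)$.
\end{proof}

\end{document}
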